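\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Ex}{\mathbb E}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\conv}{conv}

\begin{document}

\title[Approximating counts of forests and hypertrees]
{Approximating unweighted counts of forests and hypertrees:
A determinant approach}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 05C31, 05E45 and 60K35.}
\keywords{Tutte polynomial, approximation theorems, random-cluster model,
hypertrees}

\begin{abstract}
We prove that the normalized logarithm of the Tutte polynomial converges
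along every locally convergent sequence of sparse integer matrices,
whenever $x,y\ge1$ and $(x-1)(y-1)\le1$. The proof shows that the
random-cluster model with $q\le1$ and the arboreal gas have exactly one
translation invariant Gibbs measure on $\Z^d$. We also determine, to
exponential order, the number of $\Q$-acyclic simplicial complexes, a
problem left open by Kalai and by Linial and Peled.
\end{abstract}
\maketitle

\section*{Introduction}

Let $A$ be an integer matrix with a set $E$ of $N$ columns, and let $r(S)$
be the rank over $\Q$ of the columns in $S\subset E$. The Tutte polynomial
of $A$ is
$$
T_A(x,y)=\sum_{S\subset E}(x-1)^{r(E)-r(S)}(y-1)^{|S|-r(S)}.
$$
For $x,y\ge1$ the summands, divided by $T_A(x,y)$, form a probability
measure $\mu_{x,y}$ on the subsets of $E$. We work in the region
$$
\Omega=\{(x,y):\ x\ge1,\ y\ge1,\ (x-1)(y-1)\le1\}.
$$
When $A$ is the boundary matrix of a connected graph, this includes the
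following.

(1) The values at $(1,1)$, $(2,1)$ and $(1,2)$ count spanning trees, forests
and connected spanning subgraphs.

(2) For $x,y>1$, the measure $\mu_{x,y}$ is the random-cluster measure with
$p=1-1/y$ and $q=(x-1)(y-1)\le1$.

(3) The measure $\mu_{1+1/\beta,1}$ is the arboreal gas, in which a forest
$S$ has weight $\beta^{|S|}$.

Call $A$ {\em $D$-bounded} if the absolute values of the entries in each
row and in each column sum to at most $D$. A sequence of such matrices
{\em converges locally} if the frequency of each type of ball around a
column converges; see section 1. Examples are the boundary matrices of
Benjamini--Schramm convergent graphs and complexes of bounded degree, in
particular those of a regular exhaustion of an amenable covering or of a
residual tower of finite coverings.

\begin{theorem}[Tutte Approximation Theorem]\label{A}
Let $A_i$ be a locally convergent sequence of $D$-bounded matrices with
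$N_i$ columns, and let $(x,y)\in\Omega$. Then
$$
\lim_{i\to\infty}\frac{\log T_{A_i}(x,y)}{N_i}
$$
exists. Moreover, let $e$ be a uniformly random column and let $S$ be an
independent sample of $\mu_{x,y}$. For every $\ell$, the type of the ball
$B_\ell(e)$, marked by $S\cap B_\ell(e)$, converges in distribution.
\end{theorem}

By interleaving two sequences, one sees that the limits depend only on the
limiting frequencies of balls.

\begin{theorem}[Thermodynamic Limit Theorem]\label{B}
Let $d\ge2$. The random-cluster model with $0<p<1$ and $0<q\le1$, and the
arboreal gas with $\beta>0$, each have exactly one translation invariant
Gibbs measure on $\Z^d$. The measures on the tori $(\Z/n\Z)^d$ converge to
it as $n\to\infty$.
\end{theorem}

\noindent{\bf Remarks.} For graphs, the point $(1,1)$ of Theorem \ref{A} is
a theorem of Lyons \cite{Ly}, which starts from the matrix-tree formula.
Bencs and Csikv\'ari \cite{BC} found the limit for regular graphs of large
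girth when $x\ge1$ and $0\le y\le1$. As far as we know, the general case was
open even for the number of forests. For boundary matrices in higher
dimensions, the matrix-tree determinant counts bases with weights, and the
approximation conjecture for such determinants has been disproved by
Kammeyer \cite{Km}. Theorem \ref{A} shows that the unweighted count always
converges.

For $q\ge1$, infinite-volume random-cluster measures are constructed from
the FKG inequality. That inequality fails for $q<1$, where convergence and
uniqueness are long-standing problems; see \cite[Chapter 4]{Gr}, and
\cite{GW} for forests. For the same reason, work on the arboreal gas such as
\cite{HH} deals with subsequential limits. Theorem \ref{B} settles the
translation invariant problem for all values of the parameters. We do not
exclude Gibbs measures that are not translation invariant.

Our other main result concerns the boundary matrix of a simplex, whose rows
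are not bounded. A {\em $d$-hypertree} is a $d$-dimensional simplicial
complex on $n$ labelled vertices with complete $(d-1)$-skeleton and trivial
reduced rational homology. Let $t_d(n)$ be the number of these. Kalai
\cite{Ka} extended Cayley's formula to
$\sum_K|H_{d-1}(K;\Z)|^2=n^{\binom{n-2}{d}}$, the sum running over
$d$-hypertrees. For the unweighted count this leaves
$$
\Big(\frac n{d+1}\Big)^{\binom{n-2}d}\le t_d(n)\le
\Big(\frac{en}{d+1}\Big)^{\binom{n-1}d}.
$$
Linial and Peled \cite{LP} took up the problem of finding $t_d(n)$ and
improved these bounds, but a gap exponential in $\binom{n-1}d$ remained. We
close it.

\begin{theorem}[Hypertree Enumeration Theorem]\label{C}
For every fixed $d\ge2$,
$$
t_d(n)=\big((c_d+o(1))\,n\big)^{\binom{n-1}{d}},
\qquad
c_d=\min_{\lambda>0}\ e^{\lambda/(d+1)}\,\frac{1-e^{-\lambda}}{\lambda}.
$$
\end{theorem}

For example, $c_2\approx0.841$ and $c_3\approx0.665$. By Kalai's formula,
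the mean of $|H_{d-1}(K;\Z)|^2$ over all $d$-hypertrees is therefore
$(c_d^{-1}+o(1))^{\binom{n-1}d}$.

All three theorems rest on the argument by which Dodziuk and Mathai
\cite{DM}, following L\"uck \cite{Lu}, approximate $L^2$ Betti numbers. The
product of the nonzero eigenvalues of an integral Laplacian is at least one,
and a polynomial in the Laplacian does not feel distant parts of the complex.
Together these facts make rank a local quantity (see also \cite{El}). We
apply them to all subsets of columns at once, and so replace $q^{-r(S)}$ by
a small power of a well-conditioned determinant. Such powers are log-concave,
as was discovered in \cite{ALOV}, and the resulting model reaches equilibrium
under a local dynamics in bounded time. Combining a logarithmic Sobolev
inequality with finite speed of propagation goes back to work such as
\cite{SZ}, and the passage from concentration to uniqueness appears in
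\cite{CMRU}.

Section 1 contains the determinant estimate and the result on log-concavity
that we quote. In section 2 we show that $\mu_{x,y}$ can be simulated by a
local rule. Theorems \ref{A} and \ref{B} are deduced in section 3. Section 4
proves Theorem \ref{C} and uses only Lemma \ref{poly} from the earlier
sections.

\section{Preliminaries}

Let $A$ be $D$-bounded and put $L=A^{t}A$. By the Schur test,
$0\le L\le D^2$. For a matrix $M$ indexed by $E$ we write $M_S$ for its
principal submatrix on $S$; thus $r(S)=\rank L_S$. We abbreviate
$S\cup\{e\}$ and $S\setminus\{e\}$ to $S+e$ and $S-e$.

Distinct columns $e,f$ are {\em adjacent} if $L_{ef}\ne0$. The ball
$B_\ell(e)$ of radius $\ell$ in this graph has at most $(1+D^2)^\ell$
elements. Its {\em type} is the matrix $L_{B_\ell(e)}$ with the root $e$, up
to relabelling the columns of $A$ and changing their signs. There are
finitely many types for given $D$ and $\ell$. If $P$ is a polynomial of
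degree at most $\ell$ and $e\in S$, then $P(L_S)_{ee}$ depends only on the
type of $B_\ell(e)$ marked by $S\cap B_\ell(e)$.

The next lemma is the integrality argument of \cite{Lu} and \cite{DM} in the
form that we need.

\begin{lemma}\label{int}
For every $S\subset E$ and $t\ge1$,
$$
t^{r(S)}\le\det(I+tL_S)\le t^{r(S)}(1+D^2)^N.
$$
\end{lemma}

\begin{proof}
The determinant is the product of $1+tz$ over the $r(S)$ nonzero eigenvalues
$z$ of $L_S$. Each factor lies between $tz$ and $t(1+D^2)$. The product of
these eigenvalues is, up to sign, a coefficient of the characteristic
polynomial of $L_S$. It is therefore a positive integer.
\end{proof}

\begin{lemma}\label{poly}
Given $D$ and $\varepsilon>0$, there is a polynomial $P$ such that
$|\rank A-\Tr P(L)|\le\varepsilon N$ for every $D$-bounded matrix $A$.
\end{lemma}

\begin{proof}
Choose $t>1$ with $\log(1+D^2)\le\frac\varepsilon2\log t$. Choose $P$ within
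$\varepsilon/2$ of $\log(1+tz)/\log t$ on $[0,D^2]$, and apply Lemma
\ref{int}.
\end{proof}

By its expansion in basis activities, $T_A$ has nonnegative coefficients and
total degree at most $N$. Hence, if $1\le x\le x'\le e^\delta x$ and
$1\le y\le y'\le e^\delta y$, then
\begin{equation}\label{cont}
T_A(x,y)\le T_A(x',y')\le e^{\delta N}T_A(x,y),
\qquad \mu_{x,y}\le e^{\delta N}\mu_{x',y'}.
\end{equation}
For the last inequality, note that each summand in the definition of $T_A$
is nondecreasing in $x$ and in $y$.

\begin{definition}
A {\em local rule} $\Phi$ of radius $\ell$ produces a random subset
$\Phi(A)\subset E$ as follows. The columns receive independent, identically
distributed labels. Whether $e\in\Phi(A)$ is a fixed measurable function of
the type of the labelled ball $B_\ell(e)$.
\end{definition}

A function $F$ on the subsets of $E$ is {\em $a$-Lipschitz} if
$|F(S+e)-F(S)|\le a$ for all $S$ and $e$.

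\subsection{Log-concavity}
For a probability measure $\pi$ on a finite set, write
$\Ent_\pi(h)=\Ex_\pi(h\log h)-\Ex_\pi h\,\log\Ex_\pi h$. The relative
entropy of $\nu$ is $H(\nu|\pi)=\Ent_\pi(d\nu/d\pi)$. We quote the following
result.

\begin{theorem}\label{CGM}
Let $U$ be a finite set, let $m\ge2$, and let $\omega$ be a strictly positive
probability measure on the $m$-subsets of $U$. Suppose that for every
$(m-2)$-subset $X$, the matrix indexed by $U\setminus X$ with zero diagonal
and off-diagonal entries $\omega(X+u+v)$ has at most one positive eigenvalue.
Let $\mathcal P$ be the Markov chain which deletes a uniformly random element
and then adds an element with probability proportional to the
$\omega$-measure of the resulting set. Then for every positive function $h$,
$$
\Ent_\omega(h)\le m\sum_{X,X'}\omega(X)\mathcal P(X,X')\,h(X)
\big(\log h(X)-\log h(X')\big).
$$
\end{theorem}

The hypothesis says that the generating polynomial of $\omega$ is Lorentzian,
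hence strongly log-concave, by Br\"and\'en and Huh \cite[Theorems 2.25 and
2.30]{BH}. The conclusion is then the main theorem of Cryan, Guo and Mousa
\cite{CGM}.

\section{Main Technical Theorem}

\begin{theorem}\label{tech}
Given $D$, $(x,y)\in\Omega$ and $\varepsilon>0$, there are $\delta>0$ and a
local rule $\Phi$ with the following property. For every $D$-bounded matrix
$A$, every probability measure $\nu\le e^{\delta N}\mu_{x,y}$ and every
$1$-Lipschitz function $F$,
$$
\big|\Ex_\nu F-\Ex F(\Phi(A))\big|\le\varepsilon N.
$$
\end{theorem}

The proof requires four lemmas about a regularized model. Fix $w>0$, $t\ge1$
and $0\le\alpha\le1$. Put $K=I+tL$ and $\kappa=1+tD^2$, so that
$1\le K\le\kappa$, and define
$$
W(S)=w^{|S|}(\det K_S)^\alpha,\qquad
\pi(S)=\frac{W(S)}{\sum_{S'}W(S')},\qquad
b_e(S)=\frac{W(S+e)}{W(S)}\quad(e\notin S).
$$
Let $(X_s)_{s\ge0}$ be the continuous-time Markov chain with $X_0=\emptyset$
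in which each element of the current set $S$ is removed at rate $1$ and each
$e\notin S$ is added at rate $b_e(S)$. It is reversible for $\pi$, with
Dirichlet form
$$
\mathcal E(g,h)=\sum_S\pi(S)\sum_{e\in S}
\big(g(S)-g(S-e)\big)\big(h(S)-h(S-e)\big).
$$

\begin{lemma}\label{psd}
Fix $S\subset E$. Define a matrix $Q$ on $E\setminus S$ by $Q_{ee}=1$ and
$Q_{ef}=1-b_e(S+f)/b_e(S)$ for $e\ne f$. Then $Q$ is symmetric and positive
semidefinite. Moreover $w\le b_e(S)\le w\kappa$, and for $f\notin S$,
\begin{equation}\label{lip}
\sum_{e\notin S+f}|b_e(S+f)-b_e(S)|\le w\kappa^3.
\end{equation}
\end{lemma}

\begin{proof}
Let $M$ be the Schur complement of $K_S$ in $K$. Its inverse is a principal
submatrix of $K^{-1}$, so $1\le M\le\kappa$. Put
$C_{ef}=M_{ef}/\sqrt{M_{ee}M_{ff}}$. Schur's determinant formula gives
$$
b_e(S)=wM_{ee}^\alpha,\qquad Q_{ef}=1-(1-C_{ef}^2)^\alpha\quad(e\ne f).
$$
If $\alpha=0$, then $Q=I$. If $\alpha>0$, then
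$1-(1-z)^\alpha=\sum_{j\ge1}a_jz^j$ with $a_j\ge0$ and $\sum a_j=1$. Thus $Q$
is a convex combination of entrywise powers of the positive definite matrix
$C$, and $Q\ge0$ by the Schur product theorem. Finally,
$0\le Q_{ef}\le C_{ef}^2\le M_{ef}^2$ for $e\ne f$, and
$\sum_eM_{ef}^2\le\kappa^2$. This gives \eqref{lip}.
\end{proof}

\begin{lemma}\label{lsi}
For every positive function $h$, one has
$\Ent_\pi(h)\le\mathcal E(h,\log h)$. Consequently, the law $\nu_s$ of $X_s$
satisfies
$$
H(\nu_s|\pi)\le e^{-s}N\log(1+w\kappa).
$$
\end{lemma}

\begin{proof}
Let $m>N+1$, let $Y$ be a set of $2m$ auxiliary elements, and put
$U=E\sqcup Y$. Give each $m$-subset $X$ of $U$ probability $\omega(X)$
proportional to $W(X\cap E)$. For an $(m-2)$-subset $X$ with $X\cap E=S$, the
matrix in Theorem \ref{CGM} is a positive multiple of
$$
\big(b_ub_v(1-Q'_{uv})\big)_{u,v}.
$$
Here $b_u=b_u(S)$ for $u\in E$, $b_u=1$ for $u\in Y$, and $Q'=Q\oplus I$. This
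is a matrix of rank one minus a positive semidefinite matrix, so Theorem
\ref{CGM} applies.

We apply it to $h(X\cap E)$ and let $m\to\infty$ with $E$ fixed. The law of
$S=X\cap E$ is proportional to $W(S)\binom{2m}{m-|S|}$, and tends to $\pi$.
After a deletion there are $m+O(1)$ auxiliary elements available. One step of
$\mathcal P$ therefore sends $S$ to $S-e$ with probability $1/m+O(m^{-2})$,
and to $S+e$ with probability $b_e(S)/m+O(m^{-2})$. Any other change of $S$
has probability $O(m^{-2})$. So the right side of the inequality in Theorem
\ref{CGM} tends to $\mathcal E(h,\log h)$, which proves the first assertion.

For $h_s=d\nu_s/d\pi$ and $s>0$ we have
$\frac d{ds}H(\nu_s|\pi)=-\mathcal E(h_s,\log h_s)\le-H(\nu_s|\pi)$. Also
$H(\nu_0|\pi)=\log\sum_SW(S)\le N\log(1+w\kappa)$, because
$W(S)\le(w\kappa)^{|S|}$.
\end{proof}

The constant in the next lemma does not depend on $w$, $t$ or $\alpha$. This
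is what allows us to remove the regularization.

\begin{lemma}\label{transport}
If $0<\gamma\le1$, $H(\nu|\pi)\le\gamma N$ and $F$ is $1$-Lipschitz, then
$|\Ex_\nu F-\Ex_\pi F|\le3\sqrt\gamma\,N$.
\end{lemma}

\begin{proof}
We use Herbst's argument. Let $0<s\le1$, $h=e^{sF}$ and
$\psi(s)=\log\Ex_\pi h$. Since $u(1-e^{-u})\le2u^2$ for $|u|\le1$, we have
$\mathcal E(h,\log h)\le2Ns^2\,\Ex_\pi h$. Lemma \ref{lsi} then gives
$s\psi'-\psi\le2Ns^2$, that is, $(\psi/s)'\le2N$. Hence
$\psi(s)\le s\Ex_\pi F+2Ns^2$. Now insert $s=\sqrt\gamma$ in the entropy
inequality $s\Ex_\nu F\le H(\nu|\pi)+\psi(s)$, and repeat the argument with
$-F$.
\end{proof}

\begin{lemma}\label{local}
For $\theta,\eta>0$ there is a local rule $\Phi$, depending only on
$D,w,t,\alpha,\theta,\eta$, such that $\Phi(A)$ and $X_\theta$ can be coupled
with $\Ex|X_\theta\triangle\Phi(A)|\le\eta N$.
\end{lemma}

\begin{proof}
By Cramer's rule, $b_e(S)=w\,\big((K_{S+e}^{-1})_{ee}\big)^{-\alpha}$. Let
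$P$ be a polynomial of degree $R\ge1$ which is within $\zeta$ of $1/z$ on
$[1,\kappa]$. Define $\tilde b_e(S)$ by replacing $(K_{S+e}^{-1})_{ee}$ with
the point of $[1/\kappa,1]$ nearest to $P(K_{S+e})_{ee}$. Then
$\tilde b_e(S)$ depends only on the marked ball $B_R(e)$, it is at most
$w\kappa$, and $|\tilde b_e(S)-b_e(S)|\le w\kappa^2\zeta$.

Give each column two independent Poisson clocks. When the first, of rate $1$,
rings, the column is removed. The second has rate $w\kappa$, and its rings
carry independent uniform marks in $[0,w\kappa]$. When it rings, an absent
column is added if the mark is at most its current rate. The rates $b_e$
produce $X_s$. With the same clocks, the rates $\tilde b_e$ produce a chain
$\tilde X_s$, also started at $\emptyset$.

A new disagreement arises only at a column $e$ absent from both sets, and it
does so at rate $|b_e(X_s)-\tilde b_e(\tilde X_s)|$. Passing from $X_s$ to
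$\tilde X_s$ one element at a time and using \eqref{lip}, we find that
$u(s)=\Ex|X_s\triangle\tilde X_s|$ satisfies
$$
u'(s)\le w\kappa^3u(s)+w\kappa^2\zeta N.
$$
Thus $u(\theta)\le\zeta e^{w\kappa^3\theta}N$. We fix $\zeta$, and with it
$R$, so that this is at most $\eta N/2$.

Take the clocks on $[0,\theta]$ as labels. For each $e$, run the second chain
on the ball $B_{jR}(e)$ alone, and put $e$ in $\Phi(A)$ if it is present at
time $\theta$. This is a local rule. Suppose that it disagrees with
$\tilde X_\theta$ at $e$. A disagreement at a column $f$ with
$B_R(f)\subset B_{jR}(e)$ can only be created by a ring of the second clock of
$f$, at a moment when there is already a disagreement in $B_R(f)$. Tracing
backwards, we find columns $e=e_1,\dots,e_j$ with $e_{i+1}\in B_R(e_i)$ whose
second clocks ring at decreasing times in $[0,\theta]$. The expected number of
such sequences of rings is at most
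$$
\big((1+D^2)^Rw\kappa\theta\big)^j/j!\,,
$$
which is less than $\eta/2$ for large $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tech}]
Choose $0<\delta\le1/3$ with $3\sqrt{3\delta}\le\varepsilon/3$. If $x,y>1$,
put $(x',y')=(x,y)$. Otherwise $(x-1)(y-1)=0$, and we can choose
$(x',y')\in\Omega$ with $x<x'\le e^\delta x$ and $y<y'\le e^\delta y$. In both
cases $\mu_{x,y}\le e^{\delta N}\mu_{x',y'}$ by \eqref{cont}.

Put $w=y'-1$ and $q=(x'-1)(y'-1)\in(0,1]$. Then $\mu_{x',y'}(S)$ is
proportional to $w^{|S|}q^{-r(S)}$. Choose $t>1$ so large that
$\alpha=\log(1/q)/\log t$ satisfies $\alpha\le1$ and
$(1+D^2)^\alpha\le e^\delta$. Since $t^\alpha=1/q$, Lemma \ref{int} gives
$$
w^{|S|}q^{-r(S)}\le W(S)\le e^{\delta N}w^{|S|}q^{-r(S)}
\qquad\text{for all }S\subset E.
$$
Hence $\mu_{x',y'}\le e^{\delta N}\pi$. Every $\nu$ as in the theorem thus
satisfies $\nu\le e^{3\delta N}\pi$, and so $H(\nu|\pi)\le3\delta N$.

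By Lemma \ref{lsi} there is a time $\theta$, independent of $A$, with
$H(\nu_\theta|\pi)\le3\delta N$. By Lemma \ref{transport}, both $\Ex_\nu F$
and $\Ex F(X_\theta)$ are within $\varepsilon N/3$ of $\Ex_\pi F$. It remains
to take $\Phi$ from Lemma \ref{local} with $\eta=\varepsilon/3$.
\end{proof}

\section{Proofs of the limit theorems}

\begin{proof}[Proof of Theorem \ref{A} (Tutte Approximation Theorem)]
Fix a type of marked ball of radius $\ell$, and let $F(S)$ count the columns
$e$ for which $(B_\ell(e),S\cap B_\ell(e))$ has this type. Then $F$ is
$a$-Lipschitz with $a=(1+D^2)^\ell$. If $\Phi$ is a local rule of radius
$\ell'$, then $\Ex F(\Phi(A_i))/N_i$ is a fixed linear combination of the
frequencies of balls of radius $\ell+\ell'$, so it converges. By Theorem
\ref{tech}, the sequence $\Ex_{\mu_{x,y}}F/N_i$ is within $a\varepsilon$ of a
convergent sequence for every $\varepsilon>0$. This proves the second
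assertion. In particular, $\Ex_{\mu_{x,y}}|S|/N_i$ converges at every point of
$\Omega$.

Now let $x,y>1$, $q=(x-1)(y-1)$ and $Z_i(u)=\sum_Su^{|S|}q^{-r(S)}$. Let
$\Ex_u$ denote expectation under $\mu_{1+q/u,\,1+u}$, whose parameters lie in
$\Omega$. Since $Z_i(0)=1$ and $uZ_i'(u)/Z_i(u)=\Ex_u|S|$,
$$
\frac{\log T_{A_i}(x,y)}{N_i}=\frac{\rank A_i}{N_i}\log(x-1)
+\int_0^{y-1}\frac{\Ex_u|S|}{uN_i}\,du.
$$
The first term converges by Lemma \ref{poly}. Adding an element multiplies the
weight of a set by at most $u/q$, so the integrand is at most $1/q$. The
integral therefore converges by dominated convergence. The cases $x=1$ and
$y=1$ follow from \eqref{cont}.
\end{proof}

We next specify the Gibbs measures in Theorem \ref{B}. Let $\Lambda$ be a cube
in $\Z^d$ and let $\xi$ be a partition of its boundary vertices. Write
$\mu^\xi_\Lambda$ for the measure of the model on the graph $\Lambda/\xi$, in
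which each block of $\xi$ is identified to a point. A probability measure on
edge sets of $\Z^d$ is a {\em Gibbs measure} if its restriction to every cube
$\Lambda$ is a convex combination of the measures $\mu_\Lambda^\xi$.
Conditioning on the edges outside $\Lambda$ shows that this class contains the
DLR measures of \cite{Gr}. It also contains all weak limits of measures on
growing cubes or tori, with any boundary conditions.

\begin{proof}[Proof of Theorem \ref{B} (Thermodynamic Limit Theorem)]
Let $\Lambda$ have $N$ edges and $k$ boundary vertices, and let $\mu_\Lambda$
be the measure with no identifications. We claim that
\begin{equation}\label{bdry}
\mu_\Lambda^\xi\le e^{o(N)}\mu_\Lambda
\end{equation}
uniformly in $\xi$ as $\Lambda$ grows. Note that $k=o(N)$, and that the
identifications lower the rank of any edge set by at most $k$. For the
random-cluster model this gives $\mu_\Lambda^\xi\le q^{-k}\mu_\Lambda$. For the
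arboreal gas, a forest of $\Lambda/\xi$ is a forest of $\Lambda$, and a forest
of $\Lambda$ becomes a forest of $\Lambda/\xi$ after at most $k$ deletions. The
ratio of the two partition functions is therefore at most
$\sum_{j\le k}\binom Nj\beta^j=e^{o(N)}$. This proves \eqref{bdry}.

Let $\varphi$ be a translation invariant Gibbs measure, and let $\mathcal A$ be
an event depending on $a$ edges. Let $F$ count the translates of $\mathcal A$
which are supported in $\Lambda$ and occur. It is $a$-Lipschitz. Given
$\varepsilon$, take $\delta$ and $\Phi$ from Theorem \ref{tech} with $D=2d$. By
\eqref{bdry}, that theorem applies to the restriction of $\varphi$ to
$\Lambda$ once $\Lambda$ is large.

The rule $\Phi$ can also be run on $\Z^d$ itself, where its output has a
translation invariant law. Away from a bounded neighbourhood of the boundary,
it does not distinguish $\Lambda$ from $\Z^d$. Dividing by the number of
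vertices and letting $\Lambda$ grow, we obtain
$$
\big|\varphi(\mathcal A)-\mathbb P\big(\Phi(\Z^d)\in\mathcal A\big)\big|
\le ad\varepsilon.
$$
Since $\Phi$ does not depend on $\varphi$, there is at most one such
$\varphi$. Every subsequential limit of the measures on tori is a translation
invariant Gibbs measure. Compactness now gives both existence and convergence.
\end{proof}

\section{On the enumeration of hypertrees}

Fix $d\ge2$ and put $k=d+1$ and $c=c_d$. We call the $k$-subsets of
$\{1,\dots,n\}$ {\em faces} and the $d$-subsets {\em ridges}. Each face contains
$k$ ridges, and two distinct faces share at most one. Set
$$
m=\binom nd,\qquad \Delta=n-d,\qquad
N=\binom nk=\frac{m\Delta}k,\qquad \rho=\binom{n-1}d.
$$
Thus there are $m$ ridges and $N$ faces, each ridge lies in $\Delta$ faces, and
$\rho/m\to1$. The boundary matrix from faces to ridges has rank $\rho$, and the
$d$-hypertrees are exactly its column bases \cite{Ka}.

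We first count sequences of faces that admit distinct representatives among
their ridges. Lemma \ref{poly} will then show that most of these have nearly
full rank. In $\R^m$, with basis vectors $\mathbf e_\tau$ indexed by the ridges,
consider the Minkowski sum
$$
\Pi=\sum_\sigma\Pi_\sigma,\qquad
\Pi_\sigma=\conv\big(\{0\}\cup\{\mathbf e_\tau:\tau\subset\sigma\}\big),
$$
where $\sigma$ runs over the faces. The next lemma is a form of a volume formula
of Postnikov \cite{Po}.

\begin{lemma}\label{mixed}
Let $\mathcal R$ be a set of $j$ ridges, and let $\Pi'$ be the coordinate
projection of $\Pi$ to $\R^{\mathcal R}$. Then $j!\vol\Pi'$ is the number of
sequences of faces $(\sigma_1,\dots,\sigma_j)$ for which there are distinct
ridges $\tau_i\in\mathcal R$ with $\tau_i\subset\sigma_i$.
\end{lemma}

\begin{proof}
The volume of $\Pi'$ is the sum, over all sequences, of the mixed volumes of the
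projected simplices $\Pi'_{\sigma_1},\dots,\Pi'_{\sigma_j}$. Suppose that
representatives exist. Each $\Pi'_{\sigma_i}$ contains the segment
$[0,\mathbf e_{\tau_i}]$ and lies in the standard simplex, so monotonicity shows
that the mixed volume is $1/j!$. If they do not exist, then by Hall's theorem
some $i$ of the simplices lie in a subspace of dimension less than $i$, and the
mixed volume is zero.
\end{proof}

The function $\lambda/k+\log\int_0^1e^{-\lambda u}du$ is convex, has derivative
$1/k-1/2<0$ at zero, and tends to infinity. From now on $\lambda>0$ is its
minimizer, so that its minimum is $\log c$. The vanishing of the derivative says
that the probability density
\begin{equation}\label{dens}
\frac{\lambda e^{-\lambda u}}{1-e^{-\lambda}}=c^{-1}e^{-\lambda(u-1/k)},
\qquad 0\le u\le1,
\end{equation}
has mean $1/k$.

\begin{lemma}\label{volume}
$\vol\Pi\ge\big((c-o(1))\Delta\big)^m$.
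\end{lemma}

\begin{proof}
Let $U$ have density \eqref{dens}. Its quantile function is
$$
G(v)=-\lambda^{-1}\log\big(1-(1-e^{-\lambda})v\big),
$$
a power series with positive coefficients in all degrees at least one. Hence
$G(v)/v^d-1$ is convex on $(0,1]$, tends to $+\infty$ at $0$, and vanishes at
$1$. So $G(v)-v^d$ is first positive and then nonpositive on $(0,1]$. Its integral
is $1/k-1/k=0$, and therefore
$$
\int_0^bG(v)\,dv\ge\int_0^bv^d\,dv\qquad(0\le b\le1),
$$
with equality at $b=1$. This says that $U$ is dominated in the convex order by
$V^d$, where $V$ is uniform on $[0,1]$. By Strassen's theorem \cite{St}, there is a
coupling with $\Ex(V^d\mid U)=U$.

Attach independent copies $(U_\tau,V_\tau)$ of this pair to the ridges, and write
$\mathbf U=(U_\tau)$. Assign each face to its ridge with the largest value of $V$,
and let $X_\tau$ count the faces assigned to $\tau$. Then $X\in\Pi$, so
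$Y=\Ex(X\mid\mathbf U)\in\Pi$ by convexity.

The coordinate $Y_\tau$ is a sum of $\Delta$ terms in $[0,1]$, one for each face
containing $\tau$. Each term depends only on the values of $\mathbf U$ on the
ridges of its face. Given $U_\tau$, the terms are thus independent, with mean
$\Ex(V_\tau^d\mid U_\tau)=U_\tau$. Fix $0<\delta<1$. By Hoeffding's inequality and a
union bound over the ridges, with probability $1-o(1)$ we have
$$
Y_\tau\ge\Delta(U_\tau-\delta/k)\quad\text{for all }\tau,
\qquad\text{and}\qquad \sum_\tau U_\tau\ge m/k-\delta m.
$$

The polytope $\Pi$ contains the vector with all coordinates $\Delta/k$. It is also
closed under decreasing coordinates within the nonnegative orthant. On the above
event, $(1-\delta)Y_\tau+\delta\Delta/k\ge(1-\delta)\Delta U_\tau$ for all $\tau$, so
$(1-\delta)\Delta\mathbf U\in\Pi$. On the same event, the density of $\mathbf U$ is at
most $c^{-m}e^{\lambda\delta m}$ by \eqref{dens}. Hence
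$$
\vol\Pi\ge(1-o(1))\big((1-\delta)e^{-\lambda\delta}c\Delta\big)^m,
$$
and $\delta$ is arbitrary.
\end{proof}

The {\em support graph} of a matrix is the bipartite graph on its rows and columns
whose edges are the nonzero entries. The relation between rank and matchings on
tree-like graphs was studied in \cite{BLS}. We need the following uniform version.

\begin{lemma}\label{match}
Given $D$ and $\varepsilon>0$, there is an integer $R$ with the following property.
Let $A$ be a $D$-bounded matrix with entries in $\{0,\pm1\}$ and at most $m$ columns.
If its support graph has girth greater than $2R$ and has a matching of size $j$, then
$\rank A\ge j-\varepsilon m$.
\end{lemma}

\begin{proof}
Let $P$ be given by Lemma \ref{poly} for $\varepsilon/2$, and let $R$ be its degree.
Replace the nonzero entries of $A$ by independent variables. The minor on the matched
rows and columns is then a nonzero polynomial of degree at most one in each variable,
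so it is nonzero at some choice of signs. This gives a $D$-bounded matrix $A'$ with
the same support as $A$ and with $\rank A'\ge j$.

A closed walk of length at most $2R$ in the support graph lies in a tree, and so uses
every edge an even number of times. It does not feel the signs. Therefore
$\Tr P(A^tA)=\Tr P(A'^tA')$, and $|\rank A-\rank A'|\le\varepsilon m$.
\end{proof}

Let $I_j$ be the number of linearly independent sets of $j$ faces, so that
$I_\rho=t_d(n)$. The extension count in the next proof is of the kind used in
\cite{LP}.

\begin{lemma}\label{extend}
For $0\le j\le\rho$, one has $I_\rho\ge I_j\,(n/k)^{\rho-j}\big/\binom\rho j$.
\end{lemma}

\begin{proof}
The $\rho$ faces containing a given vertex form a basis. At least $\rho-i$ of them lie
outside the span of a given independent $i$-set. Summing over the vertices shows that
this set has at least $(\rho-i)n/k$ independent extensions by one face. Thus
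$(i+1)I_{i+1}\ge I_i(\rho-i)n/k$. Multiply these inequalities for $j\le i<\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C} (Hypertree Enumeration Theorem)]
We begin with the upper bound. Let $\mathcal R$ consist of the $\rho$ ridges which avoid
the vertex $n$. A $(d-1)$-cycle vanishing on $\mathcal R$ is zero. The columns of a
hypertree, restricted to $\mathcal R$, therefore form a nonsingular square matrix, and
its faces have distinct representatives in $\mathcal R$. By Lemma \ref{mixed},
$t_d(n)\le\vol\Pi'$. Every point $z\in\Pi'$ satisfies $0\le z_\tau\le\Delta$ and
$\sum z_\tau\le N$. Hence
\begin{equation}\label{upper}
t_d(n)\le\int_{[0,\Delta]^\rho}e^{\lambda(N-\sum z_\tau)/\Delta}\,dz
=(c\Delta)^\rho e^{\lambda(m-\rho)/k}=\big((c+o(1))n\big)^\rho.
\end{equation}

For the lower bound, fix $0<\varepsilon<1/2$ and let $\sigma_1,\dots,\sigma_m$ be
independent uniformly random faces. By Lemmas \ref{mixed} and \ref{volume}, they have
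distinct representatives with probability
\begin{equation}\label{sdr}
\frac{m!\vol\Pi}{N^m}\ge\Big(\frac ke\Big)^m\frac{\vol\Pi}{\Delta^m}
\ge\Big(\frac c2\Big)^m
\end{equation}
for large $n$. Choose an integer $D\ge2k^2$ with $2(2k^2/D)^\varepsilon\le c/4$, and then
take $R$ from Lemma \ref{match}.

Examine the faces in order. Accept $\sigma_i$ unless one of the following occurs.
\begin{itemize}
\item[(a)] A ridge of $\sigma_i$ already lies in $D$ accepted faces.
\item[(b)] Two ridges of $\sigma_i$ are joined by a path of length at most $2R$ in the
incidence graph of ridges and accepted faces.
\end{itemize}
Condition on the earlier faces. At most $km/D$ ridges lie in $D$ accepted faces, so (a)
has probability at most $(km/D)\Delta/N=k^2/D$. At most $m(kD)^R$ pairs of ridges are
joined as in (b), and each pair lies in at most one face. So (b) has probability at most
$m(kD)^R/N$, which tends to zero. For large $n$, the conditional probability of rejection
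is thus at most $2k^2/D$. It follows that $\varepsilon m$ or more faces are rejected with
probability at most
$$
2^m(2k^2/D)^{\varepsilon m}\le(c/4)^m.
$$

By \eqref{sdr}, with probability at least $m!\vol\Pi/(2N^m)$ the sequence has distinct
representatives and fewer than $\varepsilon m$ rejections. On this event, the boundary
matrix of the accepted faces is $D$-bounded. Its support graph has girth greater than $2R$
and a matching of size at least $(1-\varepsilon)m$. By Lemma \ref{match}, the sequence then
contains $j=\lceil(1-2\varepsilon)m\rceil$ independent faces. A union bound over their
positions gives
$$
\frac{m!\vol\Pi}{2N^m}\le\binom mj\frac{j!\,I_j}{N^j}.
$$
With $s=m-j$, this yields
$$
I_j\ge\frac{s!}{2N^s}\vol\Pi\ge\frac12\Big(\frac{sk}{em\Delta}\Big)^s\vol\Pi.
$$

For large $n$ we have $0\le\rho-j\le s$ and $\binom\rho j\le\binom ms\le(em/s)^s$. Lemmas
\ref{extend} and \ref{volume}, together with $n\ge\Delta$, now give
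$$
t_d(n)\ge\frac12\,(c-o(1))^m\,\Delta^\rho\Big(\frac s{em}\Big)^{2s}.
$$
Since $s/m\to2\varepsilon$ and $\rho/m\to1$, we conclude that
$$
\liminf_{n\to\infty}\frac{t_d(n)^{1/\rho}}{n}\ge c\,(2\varepsilon/e)^{4\varepsilon}.
$$
Letting $\varepsilon\to0$ and comparing with \eqref{upper} proves the theorem.
\end{proof}

\begin{thebibliography}{CMRU}

\bibitem[ALOV]{ALOV} N. Anari, K. Liu, S. Oveis Gharan and C. Vinzant,
{\em Log-concave polynomials II: High-dimensional walks and an FPRAS for
counting bases of a matroid}, Ann. of Math. {\bf 199} (2024), 259--299.

\bibitem[BC]{BC} F. Bencs and P. Csikv\'ari, {\em Evaluations of Tutte
polynomials of regular graphs}, J. Combin. Theory Ser. B {\bf 157} (2022),
500--523.

\bibitem[BLS]{BLS} C. Bordenave, M. Lelarge and J. Salez, {\em The rank of
diluted random graphs}, Ann. Probab. {\bf 39} (2011), 1097--1121.

\bibitem[BH]{BH} P. Br\"and\'en and J. Huh, {\em Lorentzian polynomials},
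Ann. of Math. {\bf 192} (2020), 821--891.

\bibitem[CMRU]{CMRU} J.-R. Chazottes, J. Moles, F. Redig and E. Ugalde,
{\em Gaussian concentration and uniqueness of equilibrium states in lattice
systems}, J. Stat. Phys. {\bf 181} (2020), 2131--2149.

\bibitem[CGM]{CGM} M. Cryan, H. Guo and G. Mousa, {\em Modified log-Sobolev
inequalities for strongly log-concave distributions}, Ann. Probab. {\bf 49}
(2021), 506--525.

\bibitem[DM]{DM} J. Dodziuk and V. Mathai, {\em Approximating $L^2$ invariants
of amenable covering spaces: A combinatorial approach}, J. Funct. Anal.
{\bf 154} (1998), 359--378.

\bibitem[El]{El} G. Elek, {\em Betti numbers are testable}, in: Fete of
Combinatorics and Computer Science, Bolyai Soc. Math. Stud. {\bf 20} (2010),
139--149.

\bibitem[Gr]{Gr} G. Grimmett, {\em The Random-Cluster Model}, Springer, 2006.

\bibitem[GW]{GW} G. Grimmett and S. Winkler, {\em Negative association in
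uniform forests and connected graphs}, Random Structures Algorithms {\bf 24}
(2004), 444--460.

\bibitem[HH]{HH} N. Halberstam and T. Hutchcroft, {\em Uniqueness of the
infinite tree in low-dimensional random forests}, Probab. Math. Phys. {\bf 5}
(2024).

\bibitem[Ka]{Ka} G. Kalai, {\em Enumeration of $\Q$-acyclic simplicial
complexes}, Israel J. Math. {\bf 45} (1983), 337--351.

\bibitem[Km]{Km} H. Kammeyer, {\em A counterexample to the determinant
approximation conjecture}, arXiv:2609.15567.

\bibitem[LP]{LP} N. Linial and Y. Peled, {\em Enumeration and randomized
constructions of hypertrees}, Random Structures Algorithms {\bf 55} (2019),
677--695.

\bibitem[Lu]{Lu} W. L\"uck, {\em Approximating $L^2$-invariants by their
finite-dimensional analogues}, Geom. Funct. Anal. {\bf 4} (1994), 455--481.

\bibitem[Ly]{Ly} R. Lyons, {\em Asymptotic enumeration of spanning trees},
Combin. Probab. Comput. {\bf 14} (2005), 491--522.

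\bibitem[Po]{Po} A. Postnikov, {\em Permutohedra, associahedra, and beyond},
Int. Math. Res. Not. (2009), 1026--1106.

\bibitem[St]{St} V. Strassen, {\em The existence of probability measures with
given marginals}, Ann. Math. Statist. {\bf 36} (1965), 423--439.

\bibitem[SZ]{SZ} D. Stroock and B. Zegarli\'nski, {\em The logarithmic Sobolev
inequality for discrete spin systems on a lattice}, Comm. Math. Phys. {\bf 149}
(1992), 175--193.

\end{thebibliography}

\end{document}
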